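\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\O{{\mathcal O}}
\def\TT{{\mathbf T}}
\def\uni{{\varpi}}
\def\hG{{\widehat G}}
\def\hD{{\widehat\Delta}}
\def\sub{\subseteq}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand\sg[1]{\langle #1\rangle}
\newcommand\sm[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[The congruence subgroup property]{The congruence subgroup property for cocompact lattices in positive characteristic}
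\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Serre's congruence subgroup conjecture for the groups $\SL_1(D)$, where $D$ is a division algebra over a global function field. The proof covers every anisotropic group over such a field for which the Margulis--Platonov conjecture holds. It follows that for prime $d\ge3$, every cocompact lattice of inner type in $\PGL_d(\F_q(\!(y)\!))$ defines a Ramanujan complex.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{LSV1} and \cite{LSV2}, Lubotzky, Samuels and Vishne obtain Ramanujan complexes as quotients of the Bruhat--Tits building $\B_d(F)$ of $\PGL_d(F)$, where $F$ is a local field of positive characteristic. They divide by congruence subgroups of lattices coming from division algebras, such as the lattice of Cartwright and Steger \cite{CS}. Their method is automorphic, and does not see other subgroups of finite index. Our aim is to show that, in the simply connected group and for $d\geq3$, there are no others.

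\begin{thm}\label{mainD}
Let $D$ be a central division algebra over a global function field $k$, and write $D\otimes k_v\cong\Mat_{r_v}(D_v)$ with $D_v$ a division algebra. Let $S$ be a finite set of places such that $r_v\ge2$ for all $v\in S$ and $\sum_{v\in S}(r_v-1)\ge2$. Let $\Lambda$ be an order of $D$ over the ring of $S$-integers.

Then every subgroup of finite index of $\SL_1(\Lambda)$ contains a principal congruence subgroup.
\end{thm}

Serre \cite{Serre} conjectured that the congruence kernel $C^S(G)$ of a simply connected, absolutely almost simple group is finite in higher rank. For isotropic groups this is known by work which begins with \cite{BMS} and \cite{Serre} and culminates in \cite{Rag}. It is also known for many anisotropic groups over number fields; see the survey \cite{PR2}. The groups $\SL_1(D)$ are singled out there as inaccessible, and \cite{Rap} lists them as completely open. The closest results concern infinite sets $S$, see \cite{PR3} and \cite{Rap}.

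Theorem~\ref{mainD} is a case of a more general statement. Let $T$ be the finite set of places where $G$ is anisotropic. We use the Margulis--Platonov conjecture in the following form.
\begin{itemize}
\item[(MP)] Every normal subgroup of finite index of $G(k)$ is the preimage of an open normal subgroup of $G_T=\prod_{u\in T}G(k_u)$.
\end{itemize}

\begin{thm}\label{main}
Let $G$ be an anisotropic, simply connected, absolutely almost simple group over a global function field $k$, which satisfies {\rm(MP)}. Let $S$ be a finite set of places, disjoint from $T$, with $\sum_{v\in S}\rk_{k_v}G\ge2$.

Then $C^S(G)$ is trivial.
\end{thm}

For $\SL_1(D)$, (MP) is a theorem completed by Rapinchuk--Potapchik, Segev and Segev--Seitz (see \cite[3.5]{PR2}), so Theorem~\ref{mainD} follows. The only other anisotropic groups over $k$ are special unitary groups. A proof of (MP) for all groups over function fields is given in the recent preprint \cite{OA}. Granting it, Theorem~\ref{main} settles all the anisotropic cases of Serre's higher rank conjecture in positive characteristic. Nothing else below depends on \cite{OA}.

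It is asked in \cite{LSV1} whether, for $d$ prime, every finite quotient of $\B_d(F)$ is Ramanujan. We answer this for lattices of inner type, namely those commensurable with the image of a group $\SL_1(\Lambda)$.

\begin{cor}\label{allRam}
Let $d\ge3$ be a prime and $F$ a local field of positive characteristic. The quotient of $\B_d(F)$ by any cocompact lattice of inner type in $\PGL_d(F)$ is Ramanujan. In particular, this holds for every subgroup of finite index of the Cartwright--Steger lattice.
\end{cor}

Theorem~\ref{mainD} is also the case of Serre's conjecture which Kaufman, Kazhdan and Lubotzky \cite{KKL} assume in order to obtain bounded degree coboundary expanders from Ramanujan complexes. Their construction is therefore unconditional.

Here is the idea of the proof. Suppose the congruence kernel has a finite simple quotient. If $G(k_w)=\SL_d(k_w)$ moves this quotient, its conjugates are indexed by vertices of the building at $w$. An element $\gamma$ of the lattice marks a vertex if the first power of $\gamma$ fixing the vertex is trivial in the corresponding quotient. The centralizer of $\gamma$ preserves the marking. For a random $\gamma$, the marking of a family of short orbits has no symmetries except the powers of $\gamma$, so the centralizer looks cyclic at $w$. Short orbits occur when the ratio of two eigenvalues of $\gamma$ modulo $w$ lies in a fixed field $\F_{q^e}$. For a random word of length $n$, the places where this happens have total degree at least of order $nq^e/e$. On the other hand, the centralizer contains $\Z^2$. A place where it looks cyclic gives a zero of one of a bounded number of logarithmic differentials on a curve of genus $O(n)$. For large $e$ there are too many zeros.

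Section~\ref{sec:lat} sets up the notation and quotes the results we need. Sections \ref{sec:gap} and \ref{sec:rand} provide the random elements, and Section~\ref{sec:units} bounds the places where their centralizers look cyclic. The opposite bound is obtained in Sections \ref{sec:simple} and \ref{sec:count}. It shows that few places can move the simple quotient. In Section~\ref{sec:end} we finish by approximation in maximal tori, adapting the method used for infinite $S$ in \cite{PR3} and \cite{Rap}. Section~\ref{sec:ram} treats Ramanujan complexes, and a glossary closes the paper.

\section{Lattices and their completions}\label{sec:lat}

Let $p$ be the characteristic of $k$, and $\F_q$ its field of constants. For a place $u$, we write $\O_u$ for the ring of integers of $k_u$, $\F_u\sub\O_u$ for the residue field, and $|u|=q^{\deg u}$ for its order. A uniformizer at the place under discussion is denoted by $\uni$. The ring of ad\`eles is $\A$, and $\A_S$ is obtained by omitting the places of $S$.

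Let $G$ and $S$ be as in Theorem~\ref{main}. By Harder's theorem \cite{Ha}, $G$ is of type $A$. So there is a central simple algebra $D$ of degree $d\ge2$ over a field $E$, for which one of the following holds:
\begin{itemize}
\item $E=k$ and $G(k)=\{x\in D:\Nrd x=1\}$;
\item $E/k$ is separable quadratic, $d\ge3$, $D$ has an involution $*$ of the second kind, and $G(k)=\{x\in D:\Nrd x=1,\ xx^*=1\}$.
\end{itemize}
Let $\O_E$ be the ring of elements of $E$ which are integral outside $S$, and let $\Lambda$ be an $\O_E$-order of $D$. The group $\Gamma=G(k)\cap\Lambda$ is a cocompact lattice in $G_S=\prod_{v\in S}G(k_v)$, so it is finitely generated. By strong approximation \cite{P1}, $G(k)$ is dense in $G(\A_S)$, and the closure of $\Gamma$ is a product $\prod_{u\notin S}K_u$ of compact open subgroups.

For almost every place $w\notin S$ which splits in $E$, an embedding $E\to k_w$ and a splitting of $D\otimes_Ek_w$ identify $G(k_w)$ with $\SL_d(k_w)$ and $K_w$ with $\SL_d(\O_w)$. We call these places {\it split}, and fix the identifications. For every $u\notin T$, the proper normal subgroups of $G(k_u)$ are central \cite[Chap.~I]{Mar}, and the proper open subgroups are compact \cite{P2}.

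Let $\hG$ be the completion of $G(k)$ with respect to the finite index subgroups of $\Gamma$. It contains the profinite completion $\widehat\Gamma$ as an open subgroup. The congruence kernel $C=C^S(G)$ is the profinite group defined by the exact sequence
$$1\longrightarrow C\longrightarrow\hG\stackrel{\pi}{\longrightarrow}G(\A_S)\longrightarrow1.$$
It is trivial iff every finite index subgroup of $\Gamma$ is a congruence subgroup. For $y\in\hG$, we let $y_u$ denote the component of $\pi(y)$ at $u$.

We quote two theorems. The first is the vanishing of the metaplectic kernel, due to Prasad and Rapinchuk, combined with (MP).

\begin{thm}[{\cite{PR1}; \cite[3.4, 3.6 and Thm.~3]{PR2}}]\label{meta}
No proper open subgroup of $C$ contains $[\hG,C]$.
\end{thm}

The second is needed only if $G$ has rank one at all the places of $S$. In particular, it plays no role in Section~\ref{sec:ram}.

\begin{thm}\label{selberg}
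For $v\notin T$, the group $G(k_v)$ has no almost invariant vectors in the orthogonal complement of the constants in $L^2(G(k)\backslash G(\A))$.
\end{thm}

Mohammadi and Tamam \cite{MT} prove this for groups without non-standard isogenies, which covers $d\ge3$. For $d=2$ it follows from Drinfeld's theorem \cite{Dr} and the Jacquet--Langlands correspondence.

\section{A spectral gap for all finite quotients}\label{sec:gap}

A finitely generated group has property $(\tau)$ if the trivial representation is isolated among the unitary representations with finite image. This property is invariant under commensurability. We need it for all finite quotients of $\Gamma$, congruence or not.

\begin{prop}\label{tau}
The group $\Gamma$ has property $(\tau)$.
\end{prop}

\begin{proof}
Let $\emptyset\ne S'\sub S$, and let $\Gamma'$ be the preimage in $\Gamma$ of a compact open subgroup of $G_{S-S'}$. By strong approximation $\Gamma$ is dense in $G_{S-S'}$. The latter group has no proper subgroups of finite index, so every finite index subgroup of $\Gamma$ is dense as well. Hence the $S'$-arithmetic group $\Gamma'$ maps onto every finite quotient of $\Gamma$, and we may replace $S$ by $S'$. If $S$ contains a place of rank at least two, we are done by Kazhdan's property (T) \cite[Chap.~III]{Mar}.

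We may thus assume that $G_S=G_1\times G_2$, with both factors of rank one. Passing to a congruence subgroup, we also assume that $\Gamma$ is torsion free. Let $\mathcal T$ be the tree of $G_1$. For a compact open subgroup $J\sub G_2$, consider the finite graph $Y_J=\Gamma\backslash(\mathcal T\times G_2/J)$. By Theorem~\ref{selberg} these graphs are expanders: there is $\eta>0$, independent of $J$, with
\begin{equation}\label{poinc}
\sum_{\text{edges }xy}\|f(x)-f(y)\|^2\ \ge\ \eta\sum_x\|f(x)-\bar f\|^2
\end{equation}
for every function $f$ from the vertices of $Y_J$ to a Hilbert space. Here $\bar f$ is the average of $f$.

Let $V$ be a unitary representation of $\Gamma$, of dimension $b$, with finite image and no non-zero invariant vectors. The Laplacian of $\mathcal T$ acts on the $\Gamma$-equivariant maps from the vertices of $\mathcal T\times G_2/J$ to $V$, with the norm obtained by summing over $Y_J$. Let $H_J$ be the span of the eigenfunctions with eigenvalue at most $\eta/4$, and let $t=\dim H_J$. We claim that $t\le4b$.

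Let $a_x\colon H_J\to V$ be evaluation at the vertex $x$. Then $f(x)=(a_x^*a_x)^{1/2}$ is a well defined function on $Y_J$, and $\sum_xf(x)^2$ is the identity of $H_J$. In the Hilbert--Schmidt norm we have $\sum_x\|f(x)\|^2=t$, and
$$\|f(x)-f(y)\|^2\le2\|a_x-a_y\|^2$$
by the Araki--Yamagami inequality \cite{AY}. So the left side of \eqref{poinc} is at most $\eta t/2$. If $Y_J$ has $N$ vertices, this gives $N\|\bar f\|^2\ge t/2$. On the other hand, by Cauchy--Schwarz the positive operator $\bar f$ has operator norm at most $N^{-1/2}$. Its trace is at most $(bt/N)^{1/2}$, since each $f(x)$ has rank at most $b$. Therefore $t/2\le N\|\bar f\|^2\le(bt)^{1/2}$, proving the claim. (Compare the passage from local to global correlation in \cite{BRS}.)

It follows that $\bigcup_JH_J$ is a smooth finite dimensional representation of $G_2$, so $G_2$ acts on it trivially. An element of this space is then a function on $\mathcal T$, invariant under the kernel of $\Gamma\to\GL(V)$. This kernel is dense in $G_1$, so the function is $G_1$-invariant, and its values are $\Gamma$-invariant vectors. Thus $H_J=0$.

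Finally, fix $J$ and representatives for the vertices of $Y_J$. For a unit vector $\xi\in V$, the equivariant map with value $\xi$ on the representatives has Rayleigh quotient greater than $\eta/4$. Hence one of a fixed finite set of elements of $\Gamma$ moves $\xi$ by an amount bounded below independently of $V$.
\end{proof}

\section{Random elements}\label{sec:rand}

In this section and the next, we fix a congruence subgroup
$$\Delta=G(k)\cap\prod_{u\notin S}K'_u,$$
where $K'_u\sub K_u$ is open, with equality for almost all $u$. The finitely many places with $K'_w\ne K_w$ are no longer called split. Constants may depend on $\Delta$. The closure $\hD$ of $\Delta$ in $\hG$ is its profinite completion, and we give it the Haar probability measure.

\begin{lem}\label{semigroup}
There is a finite set $\Sigma\sub\Delta$ such that $\Sigma^{-1}\Sigma$ generates $\Delta$, and every non-empty product of elements of $\Sigma$ centralizes a maximal $k_v$-split torus of $G$ for each $v\in S$.
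\end{lem}

\begin{proof}
This is a form of the ping-pong construction. Choose an apartment in the building of $G_S$, a chamber $c$ in it, and a Weyl chamber of directions. Let $J$ be the stabilizer of $c$. Let $Z$ be the centralizer of the corresponding split torus; it consists of the elements acting on the apartment by translations. Call $g$ {\it positive} if $g\in JzJ$, where $z\in Z$ translates by a vector in the open Weyl chamber. The lengths of such translations in the affine Weyl group add up, so the positive elements form a semigroup.

If $g\in JzJ$ is positive, the Weyl distance from $g^ic$ to $g^jc$ is $z^{j-i}$. So the chambers $g^ic$, $i\in\Z$, lie in an apartment \cite[Thm.~5.73]{AB}. This apartment is their convex hull, since $z$ is regular. Hence $g$ acts on it as a translation, and is conjugate to a positive element of $Z$.

Take a positive $z\in Z$. Since $\Delta$ is cocompact, there are $h\in\Delta$ and $i<j$ with $hz^ic=z^jc$, and then $z^{-i}hz^i$ is positive. After conjugating our choices, we may assume that $h$ is a positive element of $Z$. Let $U^\pm$ be the groups contracted by conjugation by $h^{\pm1}$. Then $U^+ZU^-$ is the product of the big cells of the groups $G(k_v)$. If $g=u^+zu^-$ belongs to it, then
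$$h^Ngh^N=(h^Nu^+h^{-N})(h^Nzh^N)(h^{-N}u^-h^N)$$
is positive for large $N$.

Let $s_1=1,s_2,\dots,s_r$ generate $\Delta$. As $\Delta$ is Zariski dense, there is $s\in\Delta$ with $ss_i\in U^+ZU^-$ for all $i$. Take $\Sigma=\{h^Nss_ih^N\}$ with $N$ large. Its elements are positive, and $\Sigma^{-1}\Sigma$ contains the generators $h^{-N}s_ih^N$.
\end{proof}

A product of $n$ elements of $\Sigma$ will be called a {\it word of length $n$}. Its eigenvalues are integral outside $S$, and their absolute values above $S$ are at most exponential in $n$. Let $\gamma_n$ be the product of $n$ independent uniform elements of $\Sigma$.

By Proposition~\ref{tau}, applied to the generating set $\Sigma^{-1}\Sigma$, there is $0<\theta<1$ such that averaging over $\Sigma$ has norm at most $\theta$ on the functions of mean zero on any finite coset space of $\Delta$. So if a function $f$ on $\hD$ satisfies $|f|\le1$, and is invariant under left translation by an open subgroup of index $I$, then
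\begin{equation}\label{equi}
\Big|\mathbb E f(\gamma_n)-\int_{\hD}f\Big|\le I\theta^n.
\end{equation}
We use this inequality as a sieve, in the spirit of \cite{JKZ} and \cite{LM}.

For $g\in G$ with eigenvalues $\lambda_1,\dots,\lambda_d$, let $\disc(g)=\prod_{i\ne j}(1-\lambda_i/\lambda_j)$. This is a regular function on $G$, defined over $k$. Up to sign it is the discriminant of the reduced characteristic polynomial.

\begin{prop}\label{generic}
There are $n_0$ and $c_0>0$ such that for all large $n$, with probability at least $c_0$, the word $\gamma=\gamma_n$ has the following properties:
\begin{itemize}
\item[(a)] its reduced characteristic polynomial is separable, with doubly transitive Galois group over $E$;
\item[(b)] $\disc(\gamma)$ has valuation less than $n_0$ at every $u\notin S$;
\item[(c)] its centralizer in $\Delta$ contains $\Z^2$.
\end{itemize}
\end{prop}

We call such words {\it generic}.

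\begin{proof}
Fix two large split places. Require the characteristic polynomial to be irreducible modulo the first, and to be a product of distinct irreducible factors of degrees $1$ and $d-1$ modulo the second. These congruence conditions imply (a), and they have positive measure, say $2c_0$.

Given (a), the centralizer of $\gamma$ in $G$ is a maximal torus $\TT$. By Lemma~\ref{semigroup}, $\sum_{v\in S}\rk_{k_v}\TT\ge2$. Since $\Delta$ is cocompact, the centralizer of $\gamma$ in $\Delta$ is a cocompact lattice in $\prod_{v\in S}\TT(k_v)$. This gives (c).

It remains to choose $n_0$ so that, with probability at least $1-c_0/2$, either $\disc(\gamma_n)=0$ or (b) holds. Over the separable closure of $k$, the pair $(G,\disc)$ is isomorphic to a pair defined over $\F_p$. So the reduced hypersurface $V=\{\disc=0\}$ is geometrically reduced. Hence there are an integer $n_1$ and a closed subset $V'\sub G$ of codimension at least two, outside of which $V$ is smooth and $\disc$ is locally a unit times $f^i$, with $f$ a local equation of $V$ and $i<n_1$. The same holds over $\O_u$ for almost all $u$. If $g\in K_u$ and $u^{n_1}$ divides $\disc(g)$, then either $g$ reduces to a point of $V'$, or it reduces to a point of $V-V'$ and $f(g)\equiv0\pmod{u^2}$. By the Lang--Weil bound, these $g$ have measure $O(|u|^{-2})$. So by \eqref{equi},
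$$\Pr\big(u^{n_1}\text{ divides }\disc(\gamma_n)\big)\le O(|u|^{-2})+|u|^{n_1d^2}\theta^n.$$

The pole divisor of $\disc(\gamma_n)$ has degree $O(n)$. If this element is non-zero and divisible by $u^{n_0}$, then $\deg u=O(n/n_0)$. For $n_0\ge n_1$ large enough, the last bound is therefore $O(|u|^{-2})$ for all relevant $u$, uniformly in $n$ and $n_0$. Its sum outside a fixed finite set of places is less than $c_0/4$. At each of the remaining places, the zero set of $\disc$ has measure zero. Increasing $n_0$, we make their total contribution less than $c_0/4$ for large $n$.
\end{proof}

\section{Centralizers and logarithmic differentials}\label{sec:units}

Let $w$ be a split place, and suppose that $\gamma\in\Delta$ has $d$ distinct eigenvalues in $\F_w$ modulo $w$. By Hensel's lemma, $\gamma$ is diagonal in some basis of $\O_w^d$. So is every $\delta$ in the centralizer $U$ of $\gamma$ in $\Delta$. Let $\delta_1,\dots,\delta_d$ be its diagonal entries.

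\begin{defn}
In this situation we say that $w$ is {\rm $\nu$-cyclic for $\gamma$} if, for some ordering of the basis, the homomorphism
$$U\longrightarrow(\O_w/\uni^\nu)^\times,\qquad\delta\mapsto\delta_1/\delta_2,$$
has cyclic image.
\end{defn}

We have no useful bound on the size of generators of $U$. The next proof avoids this by differentiating them, as in the Mason--Stothers theorem \cite{Mas}.

\begin{prop}\label{few}
There are constants $\nu\ge2$ and $c_1$ such that for every generic word $\gamma$ of length $n$, the places which are $\nu$-cyclic for $\gamma$ have total degree at most $c_1n$.
\end{prop}

\begin{proof}
The centralizer of $\gamma$ in $D$ is the field $E(\gamma)$. Let $L$ be its Galois closure over $E$, and $\sigma_1,\dots,\sigma_d\colon E(\gamma)\to L$ the embeddings. Put $\alpha(\delta)=\sigma_1(\delta)/\sigma_2(\delta)$. By double transitivity, the kernel of $\alpha$ on $U$ consists of scalars of norm one, and is finite. So $\alpha(U)$ has rank at least two. Let
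$$W=\{\beta\in L^\times:\beta^{p^t}\in\alpha(U)\text{ for some }t\ge0\}.$$

{\it Step 1. There is $j$, independent of $\gamma$, with $W^{p^j}\sub\alpha(U)$.} Suppose $\beta^{p^t}=\alpha(\delta)$. By double transitivity all the ratios $\sigma_1(\delta)/\sigma_i(\delta)$ are $p^t$th powers in $L$, and so is their product $\sigma_1(\delta)^d$. Since $L/E$ is separable, $\delta^d=\eta^{p^t}$ for some $\eta\in E(\gamma)$. As $p$th roots are unique, $\eta$ satisfies the equations defining $G(k)$, and $\alpha(\eta)=\beta^d$.

Let $\O'$ be the integral closure of $\O_E$ in $E(\gamma)$. Then $\eta$ is a unit of $\O'$, and $\disc(\gamma)\O'\sub\O_E[\gamma]\sub\Lambda$. By (b), every prime of $\O'$ divides $\disc(\gamma)$ to order less than $2dn_0$. Fix $j_0$ with $p^{j_0}\ge2dn_0$. Then for some $s$ prime to $p$ we have $\eta^{sp^{j_0}}\in1+\disc(\gamma)\O'$. This element lies in $\Gamma$, and its power with exponent $[\Gamma:\Delta]!$ lies in $U$. Since $W/\alpha(U)$ is a $p$-group, we can take $p^j$ to be the $p$-part of $d\,p^{j_0}[\Gamma:\Delta]!$.

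We set $\nu=p^j+1$.

{\it Step 2. Cyclic places give zeros of differentials.} The elements of $W$ are units outside $S$, so $W$ is finitely generated, of rank at least two. By its definition $W\cap L^{\times p}=W^p$. We can therefore choose $\beta_1,\beta_2\in W$ so that none of the $p^2-1$ elements
\begin{equation}\label{betas}
\beta=\beta_1^{e_1}\beta_2^{e_2},\qquad0\le e_1,e_2<p,\quad(e_1,e_2)\ne(0,0),
\end{equation}
is a $p$th power in $L$. The differentials $d\beta/\beta$ are then non-zero.

Let $w$ be $\nu$-cyclic for $\gamma$. By double transitivity there is an $E$-embedding $L\to k_w$ which carries $\alpha(\delta)$ to $\delta_1/\delta_2$ for all $\delta\in U$. It defines a place $Q$ of $L$ above $w$, with completion $k_w$. Write $\beta_i^{|w|-1}\equiv1+a_i\uni\pmod{\uni^2}$, where $a_i\in\F_w$. By Step 1, the two elements
$$\beta_i^{(|w|-1)p^j}\equiv1+a_i^{p^j}\uni^{p^j}\pmod{\uni^\nu}$$
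lie in a cyclic subgroup of $(\O_w/\uni^\nu)^\times$. So $a_1$ and $a_2$ are linearly dependent over $\F_p$. Thus one of the elements \eqref{betas} satisfies $\beta^{|w|-1}\equiv1\pmod{\uni^2}$, and $d\beta/\beta$ vanishes at $Q$.

{\it Step 3. Counting zeros.} The poles of $d\beta/\beta$ are simple and lie above $S$, and $[L:k]\le2\cdot d!$. So its zeros have total degree $O(g_L+1)$ over $\F_q$, where $g_L$ is the genus of $L$. It remains to check that $g_L=O(n)$.

Write $E=\F_q(t,z_0)$, where $t$ is a separating variable. The extension $L/\F_q(t)$ is separable, of bounded degree. So it has a primitive element $z=z_0+\sum b_i\sigma_i(\gamma)$, with the $b_i$ in a fixed finite subset of $\F_q[t]$. The pole divisors of $t$ and $z$ on $L$ have degrees $O(1)$ and $O(n)$. Riemann's inequality \cite[Cor.~3.11.4]{St} bounds $g_L$ by their product.
\end{proof}

\section{A simple quotient of the congruence kernel}\label{sec:simple}

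From here to the end of Section~\ref{sec:end} we assume that $C\ne1$. Fix an open normal subgroup $M$ of $C$ such that $A=C/M$ is simple, possibly of prime order.

Choose an open normal subgroup $R_0$ of $\widehat\Gamma$ with $R_0\cap C\sub M$. After shrinking $R_0$, we may assume that $\pi(R_0)$ is a product $\prod K'_u$. We apply the last two sections to the corresponding group $\Delta$. Since $[R_0,C]\sub M$, the group $R=R_0M$ satisfies
$$RC=\hD,\qquad R\cap C=M,\qquad[R,C]\sub M,$$
and it is normal in $\hD$.

The group $G(\A_S)=\hG/C$ acts on the set of normal subgroups of $C$. The stabilizer of $M$ is open, as it contains $\prod K'_u$.

\begin{defn}
A place $u\notin S$ is {\rm active} if $G(k_u)$ does not stabilize $M$.
\end{defn}

Let $w$ be an active split place. The stabilizer of $M$ in $G(k_w)$ is a proper open subgroup containing $K_w$, so it is equal to $K_w$. We refer to the cosets $i=gK_w$ in $G(k_w)$ as {\it vertices}. Lift $g\in G(k_w)\sub G(\A_S)$ to $\tilde g\in\hG$, and set
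$$R_i=\tilde gR\tilde g^{-1},\qquad M_i=\tilde gM\tilde g^{-1}=R_i\cap C.$$
These groups depend only on $i$, and the $M_i$ are pairwise distinct. Let $y\in\hD$ act on the vertices through $y_w$. Then $y\tilde g$ is a lift of $y_wg$ multiplied on the right by an element of $\hD$, so
\begin{equation}\label{equiv}
yR_iy^{-1}=R_{yi}.
\end{equation}
If $y$ fixes $i$, then $y\in R_iC$, and $y$ has an image in $R_iC/R_i=C/M_i$.

We need the quotients $C/M_i$ to be independent. When $A$ is abelian, this rests on the following lemma. Write $\mathrm u(x)=\sm1x01$, and view $\SL_2$ as the upper left block of $\SL_d$.

\begin{lem}\label{linear}
Fix $r,\nu\ge1$, and let $|w|$ be large in terms of $r,\nu,p$. Let $\ell$ be a prime, and $v$ a vector in a representation of $\SL_2(k_w)$ over $\F_\ell$, whose stabilizer is $\SL_2(\O_w)$. Then any $r$ of the vectors
$$v_x=\mathrm u(x)v,\qquad x\in\uni^{-\nu}\O_w/\O_w,$$
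are linearly independent.
\end{lem}

\begin{proof}
A {\it relation} is a function $a$ on $\uni^{-\nu}\O_w/\O_w$ with $\sum a(x)v_x=0$, and its {\it weight} is the size of its support. Translates of relations are relations. Suppose $a\ne0$ is a relation of weight at most $r$. We use induction on $\nu$, for all $r$ at once.

First let $\nu\ge2$, and write $\bar x\in\F_w$ for the residue of $\uni^\nu x$. For $z\in\uni^{2\nu-1}\O_w$ we have
$$\sm10z1\mathrm u(x)\in\mathrm u\Big(\frac x{1+zx}\Big)\SL_2(\O_w),\qquad\frac x{1+zx}\equiv x-zx^2\pmod{\O_w}.$$
Hence for $b\in\F_w$ and $\xi\in\F_w^\times$, the permutation
$$g(x)=x+\uni^{-1}b\,(1-\bar x^2/\xi^2)$$
preserves the space of relations. It also preserves each fiber of $x\mapsto\bar x$. It is the identity on the fiber over $\xi$, and it translates the fiber over $0$ by $\uni^{-1}b$.

Translate $a$ so that $a(0)\ne0$, and suppose its support meets the fiber over $\xi\ne0$. As the weight is less than $|w|$, we can choose $b$ so that $a\circ g-a$ is non-zero on the fiber over $0$. This relation vanishes on the fiber over $\xi$, involves no new fibers, and has at most twice the weight. After at most $r$ such steps we have a non-zero relation of weight at most $2^rr$, supported on $\uni^{1-\nu}\O_w/\O_w$. This contradicts the induction hypothesis.

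Now let $\nu=1$, and change notation so that $v_x=\mathrm u(x/\uni)v$ for $x\in\F_w$.

{\it Case 1: $\ell=p$.} The relations form a non-zero representation of the $p$-group $\F_w$, so one of them is a non-zero constant function. Thus $v=-\sum_{x\ne0}v_x$. The matrix $\sm0{-1/\uni}{\uni}0$ takes $v_x$ to $v_{-1/x}$ for $x\ne0$. So it fixes $v$, contrary to the assumption.

{\it Case 2: $\ell\ne p$.} Over $\bar\F_\ell$, the action of $\F_w$ on the span of the $v_x$ is diagonalizable, and it does not fix $v$. So some linear functional takes $v_x$ to $\psi(x)$ for all $x$, where $\psi$ is a non-trivial character of $\F_w$. Since $\diag(t,t^{-1})v_x=v_{t^2x}$, we get
$$\sum_xa(x)\psi(t^2x)=0\qquad\text{for all }t\in\F_w^\times.$$
Let $H$ be the subgroup generated by the support of $a$, so that $|H|\le p^r$. Identify the $p$th roots of unity in $\bar\F_\ell$ with the complex ones. By orthogonality and the bound on Gauss sums, each character of $H$ is the restriction of $x\mapsto\psi(t^2x)$ for at least $p^{-r}|w|-|w|^{1/2}>1$ values of $t\in\F_w$. So the Fourier transform of $a$ on $H$ vanishes, and $a=0$.
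\end{proof}

\begin{prop}\label{indep}
Fix $r$ and $\nu$, and let $w$ be a sufficiently large active split place. Let $\kappa\in K_w$, and let $I$ be a set of at most $r$ vertices of the form $\kappa\,\mathrm u(x)K_w$, with $x\in\uni^{-\nu}\O_w$. Then $C\to\prod_{i\in I}C/M_i$ is onto.
\end{prop}

\begin{proof}
If $A$ is not abelian, this holds because the $M_i$ are distinct normal subgroups with non-abelian simple quotients. If $A\cong\F_\ell$, choose $v\in\Hom(C,\F_\ell)$ with kernel $M$. The group $G(k_w)$ acts on this space, and the stabilizer of $v$ is $K_w$, since $[R,C]\sub M$. The kernel of $gv$ is $M_{gK_w}$, so Lemma~\ref{linear} applies.
\end{proof}

\section{Counting active places}\label{sec:count}

Let $\nu$ be as in Proposition~\ref{few}. We now introduce a parameter $e$. It is essential that $\theta,c_0,c_1$ and $\nu$ do not depend on it.

Let $\mathcal P_e$ be the set of active split places whose degree is divisible by $e$. For $w\in\mathcal P_e$, let $\Omega_w$ be the set of $y\in\hD$ such that, modulo $w$, the matrix $y_w$ has $d$ distinct eigenvalues in $\F_w$, two of which have their ratio in $\F_{q^e}$.

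For $e$ large, $\SL_d(\F_w)$ contains at least $\frac12q^e(|w|-1)^{d-2}$ diagonal matrices with distinct entries $\lambda_i$ and $\lambda_1/\lambda_2\in\F_{q^e}$. Indeed, for $d=2$ take $\lambda_1\in\F_{q^e}-\{0,\pm1\}$. For $d\ge3$, each ratio other than $0$ and $1$ is attained by $(|w|-1)^{d-2}$ matrices, of which $O(|w|^{d-3})$ have a repeated entry. The conjugacy class of a matrix with distinct entries has density $(|w|-1)^{1-d}$, and contains $d!$ diagonal matrices. So the measure $p_w$ of $\Omega_w$ satisfies
\begin{equation}\label{pw}
p_w\ge\frac{q^e}{2\cdot d!\,|w|}.
\end{equation}

\begin{prop}\label{many}
Fix $e$. For sufficiently large $w\in\mathcal P_e$, and for all $n$,
$$\Pr\big(\gamma_n\in\Omega_w\text{ and $w$ is not $\nu$-cyclic for }\gamma_n\big)=O_e\big(|w|^{-2}+|w|^{5\nu d^2}\theta^n\big).$$
\end{prop}

\begin{proof}
Let $\hD_w=\{y\in\hD:y_w\equiv1\pmod{\uni^{2\nu}}\}$, a normal subgroup of index at most $|w|^{2\nu d^2}$. The set $\Omega_w$ is a union of cosets of $\hD_w$. Fix one of them, $\Phi$. Choose $\kappa\in K_w$ such that
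$$\kappa^{-1}y_w\kappa\equiv\diag(\lambda_1,\dots,\lambda_d)\pmod{\uni^{2\nu}}\qquad(y\in\Phi),$$
where the residue of $\lambda_1/\lambda_2$ lies in $\F_{q^e}$. Let $X=(\O_w/\uni^\nu)^\times$, and let $a\in X$ be the class of $\lambda_1/\lambda_2$. Its order $m$ is at most $q^ep\nu$, which is independent of $w$.

For $x\in X$, consider the vertex $i(x)=\kappa\,\mathrm u(\uni^{-\nu}x)K_w$. These vertices are distinct, and $\hD_w$ fixes all of them. An element of $K_w$ congruent to $\kappa\diag(t_1,\dots,t_d)\kappa^{-1}$ modulo $\uni^{2\nu}$ takes $i(x)$ to $i(xt_1/t_2)$. In particular, each $y\in\Phi$ takes $i(x)$ to $i(ax)$, and permutes these vertices in orbits of length $m$. Define the {\it marking} of $y\in\Phi$ to be
$$P(y)=\{x\in X:y^m\in R_{i(x)}\}.$$

Suppose that $\gamma\in\Delta\cap\Phi$, and that $w$ is not $\nu$-cyclic for $\gamma$. Then some $\delta\in\Delta$ commutes with $\gamma$ and has $b=\delta_1/\delta_2\in X-\sg a$. Conjugation by $\delta$ fixes $\gamma^m$, and by \eqref{equiv} it takes $R_{i(x)}$ to $R_{i(bx)}$. Therefore
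\begin{equation}\label{sym}
bP(\gamma)=P(\gamma).
\end{equation}
We fix $b\in X-\sg a$, and bound the probability that $\gamma_n$ lies in $\Phi$ and satisfies \eqref{sym}.

First consider the normalized Haar measure on $\Phi$. We claim that for any eight elements $x$ in distinct cosets of $\sg a$, the events $x\in P(y)$ are independent, each of probability $1/|A|$. It is enough to prove this for $cy$, with $y\in\Phi$ fixed and $c$ uniform in $C$. We have
\begin{equation}\label{power}
(cy)^m=c\cdot(ycy^{-1})\cdots(y^{m-1}cy^{1-m})\cdot y^m,
\end{equation}
and the image of $y^jcy^{-j}$ in $C/M_{i(x)}$ is determined by the image of $c$ in $C/M_{i(a^{-j}x)}$. By Proposition~\ref{indep}, the $8m$ images of $c$ involved are independent and uniform. Condition on those with $j\ne0$. The first factor in \eqref{power} then shows that the images of $(cy)^m$ in the eight groups $C/M_{i(x)}$ are independent and uniform. This proves the claim.

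Multiplication by $b$ has no fixed points on $X/\sg a$. So there are $x_1,\dots,x_t\in X$, with $t\ge|X|/(3m)$, such that the $2t$ cosets $\sg ax_l$ and $\sg abx_l$ are distinct. Let $\xi_l(y)$ be $1$ if exactly one of $x_l,bx_l$ lies in $P(y)$, and $0$ otherwise. By the claim, any four of the $\xi_l$ are independent, with mean $\rho=2|A|^{-1}(1-|A|^{-1})$. Put
$$f(y)=\Big(\frac1{\rho t}\sum_{l=1}^t(\xi_l(y)-\rho)\Big)^4\qquad(y\in\Phi),$$
and $f=0$ outside $\Phi$. Then $f\ge0$, and $f(y)=1$ if $y\in\Phi$ and $bP(y)=P(y)$. Expanding the fourth power, we see that the mean of $f$ on $\Phi$ is at most $3\rho^{-4}t^{-2}=O_e(|w|^{-2\nu})$.

Now we pass to $\gamma_n$. The function $\rho^4f$ is an average of products of four factors $\xi_l-\rho$, extended by zero. Each product is bounded by $1$, and involves a set $I$ of at most $8m$ vertices, which is a union of orbits. By \eqref{equiv}, and the identity \eqref{power} with $c\in\hD_w\cap\bigcap_{i\in I}R_i$, the product is invariant under left translation by this subgroup. Since $\hD_w\sub R_iC$, its index in $\hD$ is at most $|w|^{2\nu d^2}|A|^{8m}$. So \eqref{equi} gives
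$$\mathbb Ef(\gamma_n)=O_e\big(\operatorname{vol}(\Phi)\,|w|^{-2\nu}+|w|^{2\nu d^2}\theta^n\big).$$
Sum this over the at most $|w|^\nu$ values of $b$ and the at most $|w|^{2\nu d^2}$ cosets $\Phi$, and recall that $\nu\ge2$.
\end{proof}

\begin{thm}\label{density}
There is a constant $c_2$ such that for all large $e$, the upper Dirichlet density of $\mathcal P_e$ is at most $c_2q^{-e}$.
\end{thm}

\begin{proof}
Choose $\epsilon>0$ with $q^{12\nu d^2\epsilon}\theta\le1$; it does not depend on $e$. Fix $e$, and let $n\to\infty$. Put
$$\mathcal W_n=\{w\in\mathcal P_e:\epsilon n<\deg w\le2\epsilon n\},\qquad\mu_n=\sum_{w\in\mathcal W_n}p_w.$$
For $w\in\mathcal W_n$ we have $\theta^n\le|w|^{-6\nu d^2}$, so the bound in Proposition~\ref{many} is $O_e(|w|^{-2})$. Its sum over $\mathcal W_n$ tends to zero. Thus, with probability $1-o(1)$, every $w\in\mathcal W_n$ with $\gamma_n\in\Omega_w$ is $\nu$-cyclic for $\gamma_n$.

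Let $Y$ be the number of these places. The sets $\Omega_w$ are independent for the Haar measure. Applying \eqref{equi} to each of the $O(q^{4\epsilon n})$ pairs of places, we get
$$\mathbb E(Y-\mu_n)^2\le\mu_n+O\big(q^{4\epsilon n(1+d^2)}\theta^n\big)=\mu_n+o(1).$$
If $\mu_n\ge8/c_0$, then by Chebyshev's inequality $Y\ge\mu_n/2$ with probability at least $1-c_0/2-o(1)$. By Proposition~\ref{generic}, for large $n$ there is then a generic word of length $n$ with at least $\mu_n/2$ places which are $\nu$-cyclic and have degree greater than $\epsilon n$. Proposition~\ref{few} gives $\mu_n\le2c_1/\epsilon$.

So $\mu_n\le c_3=\max(8/c_0,2c_1/\epsilon)$ for all large $n$. By \eqref{pw},
$$\sum_{w\in\mathcal W_n}|w|^{-1}\le2\cdot d!\,c_3\,q^{-e}.$$
Taking $n=2^i$ and summing over $i$, we find that for $s>1$,
$$\sum_{w\in\mathcal P_e}|w|^{-s}\le O_e(1)+2\cdot d!\,c_3\,q^{-e}\sum_{i\ge0}q^{-(s-1)\epsilon2^i}.$$
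The last sum is asymptotic to $\log_2\frac1{s-1}$ as $s\to1$, and the theorem follows.
\end{proof}

\section{Triviality of the congruence kernel}\label{sec:end}

We first show that the inactive places suffice for approximation in all maximal tori.

\begin{lem}\label{approx}
There is an integer $N\geq 1$ with the following property. For every maximal $k$-torus $\TT$ of $G$, the closed subgroup of $\TT(\A_S)$ generated by $\TT(k)$ and the groups $\TT(k_w)$, with $w$ inactive, contains all $N$th powers.
\end{lem}

\begin{proof}
Fix a large $e$ with $c_2q^{-e}<1/(4e\cdot d!)$, and let $N=2e\cdot d!$. Let $L$ be the compositum of $E$, $\F_{q^e}$ and the splitting field of $\TT$. It is a Galois extension of $k$, of degree dividing $N$.

We claim that $L^\times$ and the groups $L_Q^\times$, for $Q$ above an inactive place, generate a dense subgroup of the id\`eles of $L$. Otherwise they lie in a proper open subgroup. This subgroup has finite index, because inactive places exist, so that it contains id\`eles of non-zero degree. Class field theory gives an abelian extension $L'\ne L$ in which all these $Q$ split completely. Hence, with finitely many exceptions, a place of $k$ which splits completely in $L$ but not in $L'$ belongs to $\mathcal P_e$. By Chebotarev's theorem these places have Dirichlet density at least $1/(2[L:k])\ge1/(2N)$. This contradicts Theorem~\ref{density}.

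Since $\TT$ splits over $L$, the corresponding density statement holds in the group of ad\`elic points of $\TT$ over $L$. Now apply the norm map from $L$ to $k$, whose image contains all $[L:k]$th powers.
\end{proof}

\begin{prop}\label{inactive}
Every place $u\notin S\cup T$ is inactive.
\end{prop}

\begin{proof}
The stabilizer of $M$ in $G(k_u)$ is open, so it is enough to show that it is not compact. Choose a maximal $k_u$-torus $\TT_0$ with an element $t\in\TT_0(k_u)$ which generates an unbounded subgroup. Let $z=|A|!$. We show that $t^{Nz}$ stabilizes $M$.

Let $c\in M$. The regular elements of $\TT_0(k_u)$ accumulate at $1$, and their conjugates by any open neighborhood of $1$ form an open subset of $G(k_u)$. Recall that $G(k)$ is dense in $\hG$ and that $\pi$ is open. So there are elements $h_n\in G(k)$ tending to $c$ in $\hG$, and $g_n\to1$ in $G(k_u)$, such that the centralizer of $h_n$ is a maximal $k$-torus $\TT_n$, equal to $g_n\TT_0g_n^{-1}$ over $k_u$.

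Apply Lemma~\ref{approx} to $g_nt^Ng_n^{-1}$. We obtain $\delta_n\in\TT_n(k)$, and $\omega_n\in\TT_n(\A_S)$ supported on finitely many inactive places, such that $\omega_n\delta_n\to t^N$ in $G(\A_S)$. A lift $\tilde\omega_n\in\hG$ normalizes $M$, and commutes with $h_n$ modulo $C$. Conjugation by it therefore permutes the $|A|$ cosets of $M$ in $h_nC$, and $\tilde\omega_n^z$ fixes each of them. So $x_n=\tilde\omega_n^z\delta_n^z$ satisfies
$$x_nh_nx_n^{-1}\in h_nM,\qquad\pi(x_n)=(\omega_n\delta_n)^z\longrightarrow t^{Nz}.$$
As $C$ is compact, a subsequence of $x_n$ converges to a lift $x$ of $t^{Nz}$, and $xcx^{-1}\in M$. Since $M$ is normal in $C$, the same holds for every lift of $t^{Nz}$. This is true for all $c\in M$, so $t^{Nz}$ maps $M$ into itself. Comparing indices, it stabilizes $M$.
\end{proof}

The remaining argument is standard; compare \cite[Thm.~2]{PR2}.

\begin{proof}[Proof of Theorem~\ref{main}]
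Assume $C\ne1$, and let $M$ be as above. By Proposition~\ref{inactive}, the stabilizer of $M$ is an open subgroup of $G(\A_S)$ containing $G(\A_{S\cup T})$. Since $G_T$ is compact, it has finite index. So the intersection $M'$ of the conjugates of $M$ is open in $C$. We work in $\hG/M'$. Put $C'=C/M'$, and let $H$ be the preimage of $G(\A_{S\cup T})$.

By (MP) and the density of $G(k)$, every continuous homomorphism from $\hG$ to a finite group factors through $G_T$. Applying this to the action on $C'$, we see that $C'$ is central in $H$. The closed commutator subgroup $H'$ of $H$ maps onto $G(\A_{S\cup T})$, since the groups $G(k_u)$, $u\notin T$, are perfect. So the quotient of $\hG/M'$ by $H'$ is profinite, and the same remark shows that $H'=H$.

Let $x$ lie in the preimage of $G_T$. Then $h\mapsto[x,h]$ is a continuous homomorphism from $H$ to the abelian group $C'$, so it is trivial. Thus $x$ centralizes $C'$ as well. These elements and $H$ generate $\hG/M'$, so $[\hG,C]\sub M'$. This contradicts Theorem~\ref{meta}.
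\end{proof}

\section{Ramanujan complexes}\label{sec:ram}

Let $D$ be a central division algebra of degree $d\ge3$ over $k$, which splits at a place $v$. Put $F=k_v$ and $S=\{v\}$, and let $\Gamma=\SL_1(\Lambda)$. Since $F^\times/F^{\times d}$ is compact, the image of $\Gamma$ is a cocompact lattice in $\PGL_d(F)$. The lattices of inner type are those commensurable with such an image. The Cartwright--Steger lattice is one of them: here $k=\F_q(y)$, $F=\F_q(\!(y)\!)$, and $D$ is the cyclic algebra $\F_{q^d}(y)[z]$ with $z^d=1+y$, see \cite[Secs.~3--4]{LSV2}.

For a proper non-zero ideal $I$ of the ring of $S$-integers, let
$$\Gamma(I)=\{\gamma\in\Lambda^\times:\gamma\equiv1\pmod{I\Lambda}\}.$$
The reduced norm of such a $\gamma$ is a constant congruent to $1$, so $\Gamma(I)$ is the principal congruence subgroup of $\Gamma$. By Theorem~\ref{mainD}, every lattice commensurable with the image of $\Gamma$ contains the image of some $\Gamma(I)$. These images can be smaller than the congruence subgroups of $D^\times/k^\times$ used in \cite{LSV1}. We therefore repeat the argument of \cite[Thm.~1.2]{LSV1}, allowing central characters.

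\begin{proof}[Proof of Corollary~\ref{allRam}]
By the remark just made and \cite[Prop.~1.5]{LSV1}, it is enough to show that every infinite dimensional irreducible spherical subrepresentation $\rho$ of $L^2(\Gamma(I)\backslash\PGL_d(F))$ is tempered.

Let $K(I)\sub D^\times(\A_S)$ be the compact open subgroup of level $I$. Then $\Gamma(I)\backslash\PGL_d(F)$ is an open orbit in the compact space $D^\times\backslash D^\times(\A)/F^\times K(I)$. So $\rho$ is the component at $v$ of an automorphic representation of $D^\times(\A)$, with central character of finite order. By the global Jacquet--Langlands correspondence, proved in positive characteristic in \cite{BR}, it is also the component of a discrete automorphic representation of $\GL_d(\A)$. Since $d$ is prime, this representation is one dimensional or cuspidal \cite{MW}. The first case is excluded, and in the second $\rho$ is tempered by Lafforgue's theorem \cite{Laf}.
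\end{proof}

Theorem~\ref{mainD} also determines the finite covers of these complexes, for every $d\geq3$.

\begin{cor}
Suppose $I$ is divisible by every prime at which the completion of $\Lambda$ is not a full matrix ring. Then $\Gamma(I)$ has no non-trivial finite quotient of order prime to $p$. In particular,
$$H^1(\Gamma(I)\backslash\B_d(F),\F_\ell)=0\qquad\text{for every prime }\ell\ne p.$$
\end{cor}

\begin{proof}
By Theorem~\ref{mainD} and strong approximation, the profinite completion of $\Gamma(I)$ is the product of its closures in the groups $G(k_u)$, $u\ne v$. If $u$ divides $I$, the closure is a pro-$p$ group. Otherwise it is $\SL_d(\O_u)$, which is generated by elementary matrices, of order $p$. This proves the first claim.

A division algebra of characteristic $p$ has no elements of multiplicative order $p$, and $\Gamma(I)$ embeds in a pro-$p$ group. So $\Gamma(I)$ is torsion free. It acts freely on the contractible building, and is the fundamental group of the quotient.
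\end{proof}

For odd $q$ and $\ell=2$, this is the kind of vanishing for which Serre's conjecture is invoked in \cite{KKL}. Chapman and Lubotzky \cite{CL} obtained coboundary expanders without it, by passing to symplectic groups in characteristic zero.

\section{Glossary}

$A=C/M$ --- a finite simple quotient of $C$ (Section~\ref{sec:simple})

active --- a place $u$ such that $G(k_u)$ moves $M$

$C$ --- the congruence kernel, $\ker(\pi\colon\hG\to G(\A_S))$

$\Gamma=G(k)\cap\Lambda$ --- the $S$-arithmetic lattice

$\gamma_n$ --- a random word of length $n$ in $\Sigma$ (Section~\ref{sec:rand})

$\Delta$ --- a congruence subgroup; from Section~\ref{sec:simple} on, $\hD=RC$

generic --- a word with the properties in Proposition~\ref{generic}

$\theta$ --- the rate of equidistribution in \eqref{equi}

$M_i,R_i$ --- the conjugates of $M,R$ attached to a vertex $i$

$\nu$-cyclic --- see Section~\ref{sec:units}

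$\mathcal P_e$ --- the active split places of degree divisible by $e$

split --- a place with $G(k_w)=\SL_d(k_w)$ and $K'_w=K_w=\SL_d(\O_w)$

$T$ --- the places where $G$ is anisotropic

$\Omega_w$ --- the elements with short orbits at $w$ (Section~\ref{sec:count})

\begin{thebibliography}{LSV2}

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, Buildings: Theory and Applications, Springer, 2008.

\bibitem[AY]{AY} H.~Araki and S.~Yamagami, {\it An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981).

\bibitem[BR]{BR} A.~I.~Badulescu and Ph.~Roche, {\it Global Jacquet--Langlands correspondence for division algebras in characteristic $p$}, Int. Math. Res. Not. (2017).

\bibitem[BRS]{BRS} B.~Barak, P.~Raghavendra and D.~Steurer, {\it Rounding semidefinite programming hierarchies via global correlation}, Proc. FOCS (2011).

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, {\it Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).

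\bibitem[CS]{CS} D.~I.~Cartwright and T.~Steger, {\it A family of $\tilde A_n$-groups}, Israel J. Math. 103 (1998).

\bibitem[CL]{CL} M.~Chapman and A.~Lubotzky, {\it Stability of homomorphisms, coverings and cocycles II}, Adv. Math. (2025).

\bibitem[Dr]{Dr} V.~G.~Drinfeld, {\it Proof of the Petersson conjecture for $\GL(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988).

\bibitem[Ha]{Ha} G.~Harder, {\it \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).

\bibitem[JKZ]{JKZ} F.~Jouve, E.~Kowalski and D.~Zywina, {\it Splitting fields of characteristic polynomials of random elements in arithmetic groups}, Israel J. Math. 193 (2013).

\bibitem[KKL]{KKL} T.~Kaufman, D.~Kazhdan and A.~Lubotzky, {\it Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem[Laf]{Laf} L.~Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

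\bibitem[LM]{LM} A.~Lubotzky and C.~Meiri, {\it Sieve methods in group theory I: Powers in linear groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem[LSV1]{LSV1} A.~Lubotzky, B.~Samuels and U.~Vishne, {\it Ramanujan complexes of type $\tilde A_d$}, Israel J. Math. 149 (2005).

\bibitem[LSV2]{LSV2} A.~Lubotzky, B.~Samuels and U.~Vishne, {\it Explicit constructions of Ramanujan complexes of type $\tilde A_d$}, European J. Combin. 26 (2005).

\bibitem[Mar]{Mar} G.~A.~Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.

\bibitem[Mas]{Mas} R.~C.~Mason, Diophantine Equations over Function Fields, Cambridge Univ. Press, 1984.

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, {\it Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MT]{MT} A.~Mohammadi and N.~Tamam, {\it Property $(\tau)$ in positive characteristic}, arXiv:2202.03470.

\bibitem[OA]{OA} OpenAI, {\it The Margulis--Platonov conjecture over global function fields}, preprint (October 2026), github.com/openai/math.

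\bibitem[P1]{P1} G.~Prasad, {\it Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).

\bibitem[P2]{P2} G.~Prasad, {\it Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).

\bibitem[PR1]{PR1} G.~Prasad and A.~S.~Rapinchuk, {\it Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem[PR2]{PR2} G.~Prasad and A.~S.~Rapinchuk, {\it Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, in Collected Papers of John Milnor V, Amer. Math. Soc., 2010; arXiv:0809.1622.

\bibitem[PR3]{PR3} G.~Prasad and A.~S.~Rapinchuk, {\it On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016).

\bibitem[Rag]{Rag} M.~S.~Raghunathan, {\it On the congruence subgroup problem}, I, Publ. Math. IH\'ES 46 (1976); II, Invent. Math. 85 (1986).

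\bibitem[Rap]{Rap} A.~S.~Rapinchuk, {\it The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

\bibitem[Se]{Serre} J.-P.~Serre, {\it Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).

\bibitem[St]{St} H.~Stichtenoth, Algebraic Function Fields and Codes, 2nd ed., Springer, 2009.

\end{thebibliography}

\end{document}
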